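\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\ff}{\mathsf f}
\newcommand{\one}{\mathbf 1}
\newcommand{\hf}{\frac12}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

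\begin{document}

\title{Deformations of free field algebras and completeness of the
Drinfeld--Sokolov reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the deformations of a generalized free field algebra with finitely
many generators. They correspond to the Lie superalgebra structures on its space
of wedge modes that are compatible with a bilinear form and an action of $\slt$,
and each of them is a quantum Drinfeld--Sokolov reduction. We show that a
conformal vector forces the action of $\slt$ to be inner. It follows that in any
irreducible algebraic family of freely generated vertex operator superalgebras
with a free field limit, the general member is a $\W$-algebra of Kac, Roan and
Wakimoto. This solves the completeness problem in the Bowcock--Watts
classification of deformable $\W$-algebras. We also show that, among such
families, the principal $\W$-algebras of the classical Lie algebras and of
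$\mathfrak{osp}_{1|2l}$ are characterized by the weights and parities of their
generators.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

A $\W$-algebra, in the original sense of the word, is an extension of the
Virasoro algebra by finitely many fields whose operator products close on
normally ordered polynomials in these fields \cite{BS}. The quantum
Drinfeld--Sokolov reduction \cite{FF, BT, KRW, KW} attaches such an algebra
$\W^k(\g,f)$ to a simple Lie superalgebra $\g$ with an invariant form, an even
nilpotent element $f$ and a level $k$. Algebras with the same generating fields
also come from quite different constructions. For instance, Kac, Wang and Yan
\cite{KWY} found that certain simple quotients of the vacuum module of the
orthogonal subalgebra of $\W_{1+\infty}$ have $\Z_2$-extensions generated in
weights $2,4,\dots,2l-2,l$ or $2,4,\dots,2l,l+\hf$. These are the weights of the
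principal reductions of $\mathfrak{so}_{2l}$ and $\mathfrak{osp}_{1|2l}$.

Bowcock and Watts \cite{BW} proposed a classification of the $\W$-algebras which
exist for generic central charge $c$ and have a non-degenerate classical limit.
When the generators of such an algebra are normalized, they become generalized
free fields as $c\to\infty$. A generator of weight $\Delta$ has $2\Delta-1$
\emph{wedge modes}, which annihilate the vacuum on both sides, and to leading
order these modes span a finite-dimensional Lie algebra $\g$ containing $\slt$.
The Drinfeld--Sokolov reduction of $\g$ has this very Lie algebra of wedge modes
\cite{BW, FOT}, and it has a free field limit \cite{CL}. The pair $\slt\subset\g$,
however, records only the leading term of the linear part of the operator
products. One is thus left with the \emph{completeness problem}, cf.\
\cite{BW, BS, FORT}: is every algebra of this class a Drinfeld--Sokolov
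reduction?

As far as we know, the answer has been available only for particular lists of
weights, by solving the Jacobi identities. This was done for a small number of
generators in \cite{BFK, KaW}. The universal algebras of \cite{L, KL, CKL} handle
certain infinite lists of weights, under the assumption that the fields of lowest
weights generate. An algorithm for the first order deformations of a given freely
generated algebra is found in \cite{KQ}. We answer the question affirmatively for
all finite lists of weights, with fields of either parity and without any
positivity assumption.

Let $F$ be a free field algebra with finitely many generators. Its wedge modes
span a superspace $\g$ with a non-degenerate form and an action of $\slt$. To any
Lie bracket $\omega$ on $\g$ for which the form is invariant and $\slt$ acts by
derivations, possibly outer ones, we attach a Drinfeld--Sokolov reduction
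$\W(\omega)$. Theorem~\ref{th_main} states that every deformation of $F$ over a
complete local ring is isomorphic to some $\W(\omega)$, and that the isomorphisms
between these deformations are exactly the isomorphisms of the Lie data.

Next we show that the action of $\slt$ is inner as soon as the deformed algebra
has a conformal vector (Theorem~\ref{th_inner}). The reduction is then the one of
Kac, Roan and Wakimoto. In the case considered by Bowcock and Watts, where the
Lie algebra of wedge modes is reductive, we find that this Lie algebra and its
$\slt$-subalgebra determine the $\W$-algebra up to the choice of levels and an
affine tensor factor (Corollary~\ref{cor_bw}).

These formal results have a global consequence. In an irreducible algebraic
family of freely generated vertex operator superalgebras which has a free field
limit, all members outside a proper closed subset are Drinfeld--Sokolov
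reductions (Theorem~\ref{th_family}). If there is no generator of weight $1$ and
only one of weight $2$, then $\g$ is simple. From this we deduce that the families
of types $A$, $B$, $C$, $D$ and $\mathfrak{osp}_{1|2l}$, in particular the two which
occur in \cite{KWY}, are the only such families with their generating weights and
parities (Theorem~\ref{th_unique}).

The proof compares two descriptions of the versal deformation of $F$. A Koszul
complex shows that the first order deformations are at most as many as the
$\slt$-invariant $3$-forms on $\g$. This step is a graded version of the
computation of variational Poisson cohomology by De Sole and Kac \cite{DK2}; see
\cite{BDK} for free bosons and fermions. The argument of Bowcock and Watts shows
that the Jacobi identity is an obstruction at second order. The reduction shows
that there is no other obstruction at any order. Our construction of $\W(\omega)$
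follows \cite{BT, KW}. The one new feature is that the nilpotent element is moved
from the differential into the $2$-cocycle, so that it need not lie in $\g$.

We do not treat algebras with infinitely many generators, such as the vacuum
modules of \cite{KWY} themselves, or the cosets and orbifolds which are not freely
generated \cite{BFH}. Nor do we treat freely generated algebras which lie in no
family with a free field limit.

The sections are arranged in the order of the argument. Section~\ref{sec_free}
introduces free field algebras and wedge modes, and Section~\ref{sec_first} bounds
the space of first order deformations. In Section~\ref{sec_ds} we construct
$\W(\omega)$ over an arbitrary ring, and in Section~\ref{sec_wedge} we compute the
commutators of its wedge modes. The classification is proved in
Section~\ref{sec_class}. Conformal vectors are studied in Section~\ref{sec_conf}
and algebraic families in Section~\ref{sec_family}.

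\section{Free field algebras and wedge modes}\label{sec_free}

\subsection{Conventions}\label{subsec_conv}

Throughout, $R$ is a commutative $\C$-algebra. Vertex algebras, symmetric powers
and exterior powers are taken in the category of superspaces. We write formulas
for even elements. In general one inserts signs by the Koszul rule and reads
traces as supertraces. The translation operator is $\partial$, the vacuum is
$\one$, and $[a_\lambda b]=\sum_{n\ge0}\lambda^n a_{(n)}b/n!$.

A vertex algebra $V$ over $R$ is called \emph{graded} if
$V=\bigoplus_{\Delta\in\hf\Z_+}V_\Delta$, where the even and odd parts of each
$V_\Delta$ are free $R$-modules of finite rank, $\one\in V_0$, and
$a_{(n)}b\in V_{\Delta+\Delta'-n-1}$ for $a\in V_\Delta$, $b\in V_{\Delta'}$.
Homomorphisms are even and preserve the weight $\Delta$. A \emph{conformal
vector} is a Virasoro element $L\in V_2$ such that $L_{(0)}=\partial$ and
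$L_{(1)}$ acts by the weight.

We say that $V$ is \emph{freely generated} by homogeneous elements
$x_1,\dots,x_r$ of positive weights if the ordered monomials in the
$\partial^kx_i$, formed with the normally ordered product, are a basis of $V$.
Such a $V$ is defined by the relations which express $[{x_i}_\lambda x_j]$
through these monomials \cite{DK1}. That is, elements $x_i'\in V'$ satisfying the
same relations are the images of the $x_i$ under a unique homomorphism. Indeed,
the usual reordering argument shows that the ordered monomials in the pairs
$(x_i,x_i')$ span a subalgebra of $V\oplus V'$, and this subalgebra is the graph
of the homomorphism.

\subsection{The algebra $F(\g)$}

Let $\g$ be a finite-dimensional superspace with an even, non-degenerate,
supersymmetric form $(\cdot|\cdot)$. Suppose that
$\slt=\langle\mathsf e,\mathsf h,\ff\rangle$ acts on $\g$ by even skew operators.
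No bracket on $\g$ is given. Denote by $\g_j$, $j\in\hf\Z$, the eigenspace of
$\mathsf h$ with eigenvalue $2j$, and put
\[
 U_{j+1}=\{u\in\g_{-j}\mid \ff u=0\}\quad (j\ge0),\qquad
 U=\bigoplus_{\Delta\ge1}U_\Delta .
\]
For $u\in U_{j+1}$ let $u_m\in\g_m$ $(m=-j,-j+1,\dots,j)$ be the multiples of
$\mathsf e^{m+j}u$ determined by $u_{-j}=u$ and $\ff u_m=u_{m-1}$. The formula
$\langle u,v\rangle=(u|v_j)$ defines a non-degenerate form on $U_\Delta$,
$\Delta=j+1$, with $\langle u,v\rangle=(-1)^{2\Delta}\langle v,u\rangle$.

\begin{definition}
The \emph{free field algebra} $F=F(\g)$ is the vertex algebra freely generated by
a homogeneous basis of $U$, where $U_\Delta$ has weight $\Delta$, with
\[
 [u_\lambda v]=\langle u,v\rangle\lambda^{2\Delta-1}\qquad(u,v\in U_\Delta),
\]
and with zero bracket between generators of different weights.
\end{definition}

Every finite-dimensional graded superspace $U=\bigoplus_{\Delta\ge1}U_\Delta$ with
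forms as above arises in this way, from
$\g=\bigoplus U_\Delta\otimes\C^{2\Delta-1}$. So these are the free field algebras
of \cite{CL}, except that we have left out generators of weight $\hf$, which
always split off as a tensor factor \cite{GS}.

As a space, $F=\Sym(U[\partial])$. The operators $\partial$ and $u_{(n)}$,
$n\ge0$, are derivations of this supercommutative algebra. For $u\in U_\Delta$ we
have $u_{(n)}=0$ if $0\le n\le2\Delta-2$, and the operators $u_{(n)}$ with larger
$n$ give all the partial derivatives.

Denote by $\Gamma$ the algebraic group of even automorphisms of $\g$ which
preserve the form and commute with $\slt$. It is the group of even graded
isometries of $U$, hence a product of orthogonal and symplectic groups, and it
acts on $F$. Denote by $\Omega$ the space of even, skew-symmetric,
$\slt$-invariant $3$-forms on $\g$.

\begin{lemma}\label{lem_der}
Every even derivation of the vertex algebra $F$ which preserves weights comes
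from a unique element of the Lie algebra of $\Gamma$.
\end{lemma}

\begin{proof}
An element of $F_\Delta$ is the sum of an element of $U_\Delta$ and a polynomial
in the generators of lower weights and their derivatives. Hence $U_\Delta$
consists of those $x\in F_\Delta$ for which $[y_\lambda x]=0$ for all $y$ of
weight less than $\Delta$. Therefore a derivation preserves $U_\Delta$. Its
restriction to $U$ is skew and determines it.
\end{proof}

\subsection{Wedge modes}

For a vertex algebra $V$ put $\LL(V)=V[t]/(\partial+\partial_t)V[t]$, and write
$a[p]$ for the class of $a\,p(t)$. This is a Lie superalgebra with the bracket
\[
 \big[a[p],b[q]\big]=\sum_{i\ge0}(a_{(i)}b)\big[p^{(i)}q/i!\big].
\]
Note that $\one[p]=0$ and $(\partial a)[p]=-a[p']$. Derivations of $V$ act on
$\LL(V)$ by derivations.

\begin{lemma}\label{lem_flat}
Let $(R,\m)$ be an Artinian local algebra with residue field $\C$, and let $V$ be
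a vertex algebra which is free over $R$. Suppose that $V/\m V$ is, as a
$\C[\partial]$-module, the symmetric algebra of a free $\C[\partial]$-module,
with unit $\one$. Then
\begin{equation}\label{eq_seq}
 0\longrightarrow V[t]/R\one\xrightarrow{\ \partial+\partial_t\ }V[t]
 \longrightarrow\LL(V)\longrightarrow0
\end{equation}
is an exact sequence of free $R$-modules.
\end{lemma}

\begin{proof}
On $V/\m V$ the kernel of $\partial$ is $\C\one$, and $\one$ is not in the image.
Looking at the two highest coefficients in $t$, we see that the first map in
(\ref{eq_seq}) is injective modulo $\m$. Over an Artinian local ring such a map of
free modules is injective and has a free cokernel.
\end{proof}

The \emph{wedge modes} of $F$ are the elements $u[p]\in\LL(F)$ with
$u\in U_{j+1}$ and $\deg p\le2j$. They are central. For such $u$ and $p$ put
$\xi(u,p)=\sum_m(-1)^{m+j}p^{(m+j)}(0)\,u_m\in\g$. Then
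\begin{equation}\label{eq_flatsec}
 e^{-t\ff}\,\xi(u,p)=\sum_{m=-j}^{j}(-1)^{m+j}p^{(m+j)}(t)\,u_m ,
\end{equation}
since both sides are annihilated by $\partial_t+\ff$ and agree at $t=0$. We
identify the span of the wedge modes with $\g$ by $u[p]\mapsto\xi(u,p)$. Thus
$\g$ lies in the center of $\LL(F)$, the mode $u[1]$ is identified with $u$, and
the derivation $\partial$ acts on $\g\subset\LL(F)$ as $\ff$.

\section{First order deformations}\label{sec_first}

By a \emph{local base} we mean a complete local Noetherian $\C$-algebra $(R,\m)$
with residue field $\C$. A \emph{deformation} of $F$ over $R$ is a graded vertex
algebra $V$ over $R$ together with an isomorphism $V/\m V\cong F$. Isomorphisms
of deformations are required to induce the identity of $F$. For Artinian $R$ let
$\Def(R)$ be the set of isomorphism classes. We write $\C[\ep]$ for the dual
numbers.

Let $R'\to R\leftarrow R''$ be maps of Artinian local bases, the second one
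surjective. Let $V'$ and $V''$ be deformations over $R'$ and $R''$ which induce
the same deformation $V$ over $R$. By \cite[Lemma 3.4]{S}, applied to each weight
space, $V'\times_VV''$ is a deformation over $R'\times_RR''$ which induces $V'$
and $V''$. By \cite[Corollary 3.6]{S}, every deformation over $R'\times_RR''$ is
the fibre product of the deformations it induces. So $\Def$ satisfies the
conditions (H1) and (H2) of Schlessinger \cite{S}. In particular
$T=\Def(\C[\ep])$ is a vector space.

\begin{proposition}\label{prop_tangent}
We have $\dim T\le\dim\Omega$.
\end{proposition}

\begin{proof}
Let $V$ be a deformation over $\C[\ep]$. Choose an even graded linear lift
$u\mapsto\tilde u$ of $U$ to $V$, and write
\[
 [\tilde u_\lambda\tilde v]=[u_\lambda v]+\ep P_\lambda(u,v),\qquad
 P_\lambda(u,v)\in F[\lambda].
\]
Since $[u_\lambda v]$ is a multiple of $\one$, skew-symmetry and the Jacobi
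identity give $P_\lambda(u,v)=-P_{-\lambda-\partial}(v,u)$ and
\begin{equation}\label{eq_cocycle}
 [u_\lambda P_\mu(v,w)]-[v_\mu P_\lambda(u,w)]
 +[w_{-\lambda-\mu-\partial}P_\lambda(u,v)]=0,
\end{equation}
the brackets being taken in $F$. Replacing $\tilde u$ by $\tilde u+\ep B(u)$ adds
to $P$ the expression
\begin{equation}\label{eq_cobound}
 [u_\lambda B(v)]-[v_{-\lambda-\partial}B(u)] .
\end{equation}
If $P=0$, then $u\mapsto\tilde u$ extends to a homomorphism $F[\ep]\to V$, which
is an isomorphism because it is one modulo $\ep$. Also $P$ is linear for the vector
space structure of $T$. Hence $T$ embeds in the space of solutions of
(\ref{eq_cocycle}) modulo the expressions (\ref{eq_cobound}). We now compute this
space.

Put $M=U[\partial]$ and $M'=U^*[\lambda]$, where $\partial$ acts on $M'$ as
$\lambda$. Let
\[
 \mathcal K=\Sym(M)\otimes\Lambda(M'),\qquad
 \mathcal K^k=F\otimes\Lambda^k(M').
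\]
An element of $\mathcal K^k$ is a skew-symmetric map
$U^{\otimes k}\to F[\lambda_1,\dots,\lambda_k]$, and $\partial$ acts on it as
$\partial+\lambda_1+\dots+\lambda_k$. Define
\[
 (\delta P)(v^0,\dots,v^k)=\sum_{i=0}^k(-1)^i
 \big[{v^i}_{\lambda_i}P(v^0,\dots,\widehat{v^i},\dots,v^k)\big].
\]
Then (\ref{eq_cocycle}) says that $P$ is a $2$-cocycle of
$\mathcal K/\partial\mathcal K$, and (\ref{eq_cobound}) is the coboundary of $B$.
Give $\partial^iv\in M$ the degree $\Delta+i$ for $v\in U_\Delta$, and give
$v^*\lambda^i\in M'$ the degree $i+1-\Delta$ for $v^*\in U_\Delta^*$. The cochains
$P$ and $B$ above are precisely the even ones of degree $1$.

As $[u_\lambda\,\cdot\,]$ is a derivation of $\Sym(M)$, the map $\delta$ is the
Koszul differential of the $\C[\partial]$-linear map
\[
 M\longrightarrow M',\qquad
 \partial^iv\longmapsto\langle\,\cdot\,,v\rangle\,\lambda^{i+2\Delta-1}
 \quad(v\in U_\Delta).
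\]
This map preserves degrees and is injective. Its cokernel is
\[
 Y=\bigoplus_\Delta U_\Delta^*\otimes\C[\lambda]/(\lambda^{2\Delta-1}).
\]
The degrees in the summand of $Y$ indexed by $\Delta$ run from $1-\Delta$ to
$\Delta-1$. So we may identify $Y$ with the $\slt$-module $\g^*$, in such a way
that the degree is half the eigenvalue of $\mathsf h$ and $\partial$ is the
raising operator.

Let $\mathcal K_n\subset\mathcal K$ be the subcomplex spanned by products of $n$
elements of $M\oplus M'$. By exactness of the Koszul complex,
$H^k(\mathcal K_n)=0$ for $k\ne n$ and $H^n(\mathcal K_n)=\Lambda^nY$. For $n\ge1$
the operator $\partial$ is injective on $\mathcal K_n$. The long exact sequence
now shows that $H^2(\mathcal K_n/\partial\mathcal K_n)$ vanishes for $n\ne2,3$.
Its part of degree $1$ equals
\[
 (\Lambda^2Y)_1/\partial(\Lambda^2Y)_0\quad(n=2),\qquad
 \ker\big(\partial:(\Lambda^3Y)_0\to(\Lambda^3Y)_1\big)\quad(n=3).
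\]
By the representation theory of $\slt$, the first space is zero and the second is
$(\Lambda^3Y)^{\slt}$. The even part of the latter is $\Omega$.
\end{proof}

\section{Drinfeld--Sokolov reduction over a ring}\label{sec_ds}

\subsection{The complex}

An element $\omega\in\Omega\otimes R$ defines a skew-symmetric bracket on
$\g\otimes R$ by $([a,b]|c)=\omega(a,b,c)$. The form is invariant for this
bracket and $\slt$ acts by derivations. Denote by $\Lie(R)$ the set of $\omega$
for which the Jacobi identity holds, and by $\g_\omega$ the resulting Lie
superalgebra. Fix $\omega\in\Lie(R)$.

Put $\n=\bigoplus_{j>0}\g_j$ and $\mathfrak b=\bigoplus_{j\le0}\g_j$, with
projections $\pi$ and $\pi'$ respectively. Let $\{n_\alpha\}$ be a homogeneous
basis of $\n$. Consider currents $a\in\g$, neutral fields $\Phi_a$ $(a\in\g_{1/2})$
of the same parity as $a$, and ghosts $\varphi_a$ $(a\in\n)$ and $\varphi^\alpha$
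of parity opposite to that of $a$ and $n_\alpha$. Their non-zero brackets are
given by
\begin{gather}
 [a_\lambda b]=[a,b]+\big((\lambda+\ff)a\,\big|\,b\big),\label{eq_aff}\\
 [{\Phi_a}_\lambda\Phi_b]=-(\ff a|b),\qquad
 [{\varphi_{n_\alpha}}_\lambda\varphi^\beta]=\delta_\alpha^\beta.\nonumber
\end{gather}
The Jacobi identity holds in (\ref{eq_aff}) because $\ff$ is a skew derivation.
Let $C$ be the universal enveloping vertex algebra of these fields. It is free
over $R$ by the PBW theorem. For $a,n_\alpha\in\g_j$ we give $a$ and $\varphi_a$
the weight $1-j$ and $\varphi^\alpha$ the weight $j$. The fields $\Phi_a$ have
weight $\hf$. The \emph{ghost degree} is $1$ for $\varphi^\alpha$, $-1$ for
$\varphi_a$, and $0$ for the other fields.

Put $\Phi_a=0$ for $a\in\g_j$, $j\ge1$, and $\hat a=a+\Phi_a$ for $a\in\n$. Then
$[\hat a_\lambda\hat b]=\widehat{[a,b]}$, with no central term. The Killing form of
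$\n$ vanishes. Hence, by the standard BRST computation (cf.\ \cite{KRW}), the
zero mode $Q$ of the field
\[
 \sum_\alpha\hat n_\alpha\varphi^\alpha
 -\hf\sum_{\alpha,\beta}\varphi_{[n_\alpha,n_\beta]}\varphi^\alpha\varphi^\beta
\]
satisfies $Q^2=0$. It is an odd derivation of $C$ of ghost degree $1$, and it
preserves weights.

For an endomorphism $x$ of $\n$ let
$G(x)=\sum_\alpha{:}\varphi_{xn_\alpha}\varphi^\alpha{:}$. Wick's formula gives
\[
 [G(x)_\lambda\varphi_a]=\varphi_{xa},\qquad
 [G(x)_\lambda G(y)]=G([x,y])+\lambda\tr(xy).
\]
For $v,v'\in\g$ put
\begin{gather*}
 \rho(v)=\pi\circ\ad v|_{\n},\qquad
 \kappa(v,v')=(v|v')+\tr\rho(v)\rho(v'),\\
 J^v=v+G(\rho(v)),\qquad X^v=J^{\pi'v}-\Phi_{\pi v}.
\end{gather*}
Thus $X^v=J^v$ on $\mathfrak b$, $X^v=-\Phi_v$ on $\g_{1/2}$, and $X^v=0$ on
$\g_j$ for $j\ge1$. Directly from the definition of $Q$ we have
$Q\varphi_a=J^a+\Phi_a$, and $Q\varphi^\alpha$ is a quadratic expression in the
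$\varphi^\beta$.

\begin{lemma}\label{lem_QX}
For $v\in\g_j$, $j\le\hf$, we have
\begin{equation}\label{eq_QX}
 QX^v=\sum_\alpha\Big((\ff n_\alpha|v)\varphi^\alpha
 +\kappa(n_\alpha,v)\,\partial\varphi^\alpha
 +{:}\varphi^\alpha X^{[n_\alpha,v]}{:}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For $j=\hf$ only the first term on the right survives, and the formula follows
from the bracket of the $\Phi_a$. Let $v\in\mathfrak b$. An element of ghost
degree $1$ is determined by its $\lambda$-brackets with all the $\varphi_a$, since
these give its partial derivatives with respect to the
$\partial^k\varphi^\alpha$. Applying $Q$ to
$[{\varphi_a}_\lambda J^v]=\varphi_{\pi[a,v]}$ we get
\begin{align*}
 [{\varphi_a}_\lambda QJ^v]
 &=[{J^a}_\lambda J^v]-J^{\pi[a,v]}-\Phi_{\pi[a,v]}\\
 &=(\ff a|v)+\lambda\kappa(a,v)+X^{[a,v]}
   +G\big([\rho(a),\rho(v)]-\rho([a,v])\big).
\end{align*}
By the Jacobi identity, the argument of $G$ sends $b\in\n$ to
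$\pi[a,\pi'[b,v]]$. So the last term equals
\[
 \sum_\alpha{:}\varphi_{\pi[a,\pi'[n_\alpha,v]]}\varphi^\alpha{:}
 =-\sum_\alpha{:}\varphi^\alpha[{\varphi_a}_\lambda X^{[n_\alpha,v]}]{:}\,.
\]
The total is the bracket of $\varphi_a$ with the right side of (\ref{eq_QX}).
\end{proof}

\subsection{The algebra $\W(\omega)$}

Let $C^-\subset C$ be the subalgebra generated by the $X^v$ and the
$\varphi^\alpha$. Since $\rho$ is a representation of $\mathfrak b$, we have
$[{J^v}_\lambda J^{v'}]=J^{[v,v']}+\lambda\kappa(v,v')$ for $v,v'\in\mathfrak b$.
Also $[{J^v}_\lambda\varphi^\alpha]$ is a linear combination of the
$\varphi^\beta$. The field $J^v$ differs from $v$ by ghost terms only. It follows
that $C^-$ is freely generated by the $\varphi^\alpha$ and the $X^v$, where $v$
runs over a homogeneous basis of $\g_{\le1/2}$. These generators have positive
weights, so $C^-$ is a graded vertex algebra. Its ghost degrees are non-negative,
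and it is stable under $Q$ by Lemma~\ref{lem_QX}.

\begin{definition}
$\W(\omega)$ is the kernel of $Q$ on the part of $C^-$ of ghost degree $0$.
\end{definition}

\begin{proposition}\label{prop_W}
The vertex algebra $\W(\omega)$ is graded. It is freely generated by elements with
the same weights and parities as a homogeneous basis of $U$. Its formation
commutes with any change of rings $R\to R'$, and $H^i(C^-)=0$ for $i>0$.
\end{proposition}

\begin{proof}
Filter $C^-$ by giving a generator of weight $\Delta$, and each of its derivatives,
the filtration degree $\Delta-\frac14$. The filtration is finite in each weight.
The bracket of two generators has filtration degree less than the sum of their
degrees. So the associated graded algebra is the free supercommutative
differential algebra on the generators.

The first term of (\ref{eq_QX}) has the same filtration degree as $X^v$. The other
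two terms have smaller degree, and $Q\varphi^\alpha$ has smaller degree than
$\varphi^\alpha$. Hence the induced differential is the Koszul differential of the
map
\[
 \g_{\le1/2}[\partial]\longrightarrow\n^*[\partial],\qquad
 v\longmapsto-(\,\cdot\,|\ff v).
\]
This map does not depend on $\omega$. It is surjective with kernel $U[\partial]$.
The cohomology of the associated graded complex is therefore
$\Sym(U[\partial])\otimes R$, placed in ghost degree $0$.

It follows that $H^i(C^-)=0$ for $i>0$ and that $\W(\omega)$ has associated
graded algebra $\Sym(U[\partial])\otimes R$. Any cocycles with leading terms $X^u$,
for $u$ in a homogeneous basis of $U$, are then free generators. In each weight
$C^-$ is a finite resolution of $\W(\omega)$ by free modules. Such a resolution
splits, which gives the statement on change of rings.
\end{proof}

An element $g\in\Gamma(R)$ induces an isomorphism
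$\W(g):\W(\omega)\to\W(g\omega)$. An orthogonal decomposition of $\g_\omega$ into
$\slt$-stable ideals induces a decomposition of $\W(\omega)$ into a tensor product.

\begin{remark}\label{rem_krw}
Suppose that $R$ is a field and that $\slt$ acts through the adjoint action of a
triple $e,h,f\in\g_\omega$. The fields $a'=a+(f|a)$ satisfy
$[{a'}_\lambda b']=[a,b]'+\lambda(a|b)$, and $\hat a=a'-(f|a)+\Phi_a$. So $(C,Q)$ is
the complex of \cite{KRW} for the nilpotent element $-f$, which is conjugate to
$f$, and $C^-$ is the subcomplex which computes its cohomology in
\cite[Section 4]{KW}. In this case we write $\W(\omega)=\W(\g_\omega,f)$ and call it
a \emph{Kac--Roan--Wakimoto algebra}. The level is contained in the form. If
$\g_\omega$ is simple and $(\cdot|\cdot)$ is $k$ times its normalized form, this
is the usual $\W^k(\g_\omega,f)$. If $f=0$, it is the affine vertex algebra.
\end{remark}

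\subsection{The case $\omega=0$}

For $u\in U_{j+1}\otimes R$ and any $\omega$, put
\[
 E(u)=\sum_{m=-j}^j\partial^{m+j}u_m\in C .
\]

\begin{lemma}\label{lem_central}
If $u$ is central in $\g_\omega$, then $QE(u)=0$, and $E(u)_{(n)}=0$ on $C$ for
$0\le n\le2j$.
\end{lemma}

\begin{proof}
The center is stable under $\slt$, so all the $u_m$ are central. For $b\in\g$,
formula (\ref{eq_aff}) gives
\begin{equation}\label{eq_bE}
 [b_\lambda E(u)]=\sum_m\lambda^{m+j}\big(b\,\big|\,(\lambda-\ff)u_m\big)
 =(b|u_j)\lambda^{2j+1}.
\end{equation}
As $u_j$ is orthogonal to $\n$, the field $E(u)$ commutes with the $\hat a$. It
also commutes with the ghosts, so $QE(u)=0$. By (\ref{eq_bE}) and the commutator
formula, $E(u)_{(n)}$ commutes with the modes of all generators for $0\le n\le2j$.
It annihilates $\one$, so it is zero.
\end{proof}

\begin{proposition}\label{prop_zero}
Let $R=\C$ and $\omega=0$. Then $\W(0)\cong F$, compatibly with the action of
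$\Gamma$, and the generator $u\in U$ is cohomologous in $C$ to $E(u)$. The
inclusion $\W(0)\to C$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Here $J^v=v$ and $Q\varphi_a=\hat a$. For $u\in U_{j+1}$ the element
\[
 w(u)=\sum_m\partial^{m+j}X^{u_m}=E(u)-Q\sum_{m>0}\partial^{m+j}\varphi_{u_m}
\]
is a cocycle in $C^-$ with leading term $X^u$. So the $w(u)$ generate $\W(0)$
freely. The $\hat a$ commute with each other and with the $E(u)$. Thus
$[w(u)_\lambda w(v)]=[E(u)_\lambda E(v)]$, which equals the bracket of $u$ and $v$
in $F$ by (\ref{eq_bE}).

Now $C$ is the symmetric algebra of the span of its generators and their
derivatives, and $Q$ is a linear differential. This span is the direct sum of the
corresponding complex for $C^-$ and the acyclic complex spanned by the
$\partial^k\varphi_a$ and $\partial^k\hat a$. The K\"unneth formula gives the last
statement.
\end{proof}

For a local base $R$ let $\Lie(\m)$ be the set of $\omega\in\Lie(R)$ which vanish
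modulo $\m$. By Propositions~\ref{prop_W} and~\ref{prop_zero}, $\W(\omega)$ is a
deformation of $F$ for every $\omega\in\Lie(\m)$.

\section{Commutators of wedge modes}\label{sec_wedge}

In this section $R$ is an Artinian local base and $\omega\in\Lie(\m)$. We write
$\W$ for $\W(\omega)$.

\begin{lemma}\label{lem_qis}
The maps $\W\to C$ and $\LL(\W)\to\LL(C)$ are quasi-isomorphisms.
\end{lemma}

\begin{proof}
The first is a map of complexes of free modules which is a quasi-isomorphism
modulo $\m$. Filtering by powers of $\m$ shows that it is a quasi-isomorphism. The
second statement follows from the exact sequences (\ref{eq_seq}) for $\W$ and $C$.
\end{proof}

Let $I\subset\m$ be an ideal with $\m I=0$. By Lemma~\ref{lem_flat} we have
$I\LL(\W)=I\otimes\LL(F)$, and this contains $I\otimes\g$.

\begin{lemma}\label{lem_wedge}
Let $u\in U_{j+1}\otimes R$ satisfy $[u,\g]\subset I\otimes\g$. Let $y\in\W$ be
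cohomologous to an element of $E(u)+IC$, and let $\deg p\le2j$. If
$\hat\eta\in\LL(\W)$ reduces modulo $\m$ to $\eta\in\g$, then
\[
 \big[y[p],\hat\eta\big]=[\xi(u,p),\eta]\in I\otimes\g .
\]
\end{lemma}

\begin{proof}
For $\zeta\in\g_\omega$ let $A_\zeta\in\LL(C)$ be the class of
$e^{-t\ff}\zeta\in C[t]$. The central terms of (\ref{eq_aff}) vanish in $\LL(C)$,
and $e^{-t\ff}$ is an automorphism. Hence
$[A_\zeta,A_{\zeta'}]=A_{[\zeta,\zeta']}$. Put $\xi=\xi(u,p)$. By
(\ref{eq_flatsec}) we have $E(u)[p]=A_\xi$. So $y[p]$ is cohomologous to a cocycle
in $A_\xi+I\LL(C)$. By Proposition~\ref{prop_zero}, $\hat\eta$ is cohomologous to
a cocycle in $A_\eta+\m\LL(C)$.

Apply Lemma~\ref{lem_central} over $R/I$ and over $\C$. It shows that $\ad A_\xi$
takes values in $I\LL(C)$ and that $\ad A_\eta$ takes values in $\m\LL(C)$. Since
$\m I=0$, the bracket of our two cocycles is $[A_\xi,A_\eta]=A_{[\xi,\eta]}$. By
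Proposition~\ref{prop_zero} again, this is cohomologous to the element
$[\xi,\eta]$ of $I\LL(\W)$. The claim follows from Lemma~\ref{lem_qis}.
\end{proof}

\begin{corollary}\label{cor_first}
1) Let $\m^2=0$ and $\omega\in\Omega\otimes\m$. If $\hat\xi,\hat\eta\in\LL(\W)$ are
any lifts of $\xi,\eta\in\g$, then $[\hat\xi,\hat\eta]=[\xi,\eta]$.

2) The map $\nu\mapsto\W(\ep\nu)$ is a linear isomorphism $\Omega\to T$.
\end{corollary}

\begin{proof}
The Jacobi identity is automatic when $\m^2=0$. The left side in 1) does not
depend on the lifts, since $\xi$ and $\eta$ are central in $\LL(F)$. So 1) is
Lemma~\ref{lem_wedge} with $I=\m$. The map in 2) is linear because $\W$ commutes
with change of rings. By 1) one recovers $\nu$ from the deformation
$\W(\ep\nu)$, so the map is injective. It is bijective by
Proposition~\ref{prop_tangent}.
\end{proof}

The next lemma is the argument of \cite{BW} in our setting.

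\begin{lemma}\label{lem_second}
Let $\m^3=0$, and let $V$ be any deformation of $F$ over $R$. Suppose that
$V/\m^2V\cong\W(\nu)$, where $\nu\in\Omega\otimes\m/\m^2$. Then the bracket $\nu$
satisfies the Jacobi identity, as an identity in $\m^2\otimes\g$.
\end{lemma}

\begin{proof}
Choose a linear lift $\xi\mapsto\hat\xi$ of $\g$ to $\LL(V)$. The operator
$\ad\hat\zeta$ takes values in $\m\LL(V)$, so it annihilates $\m^2\LL(V)$. By
Corollary~\ref{cor_first}, $[\hat\xi,\hat\eta]$ is congruent to $[\xi,\eta]$ modulo
$\m^2\LL(V)$. Using this twice, we obtain
$[\hat\zeta,[\hat\xi,\hat\eta]]=[\zeta,[\xi,\eta]]$ in
$\m^2\LL(V)=\m^2\otimes\LL(F)$. It remains to use the Jacobi identity in $\LL(V)$.
\end{proof}

\section{Classification of deformations}\label{sec_class}

\begin{theorem}\label{th_main}
Let $F=F(\g)$ be a free field algebra and let $(R,\m)$ be a local base.

1) Every deformation of $F$ over $R$ is isomorphic to $\W(\omega)$ for some
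$\omega\in\Lie(\m)$.

2) Let $\omega,\omega'\in\Lie(\m)$. Every isomorphism of deformations
$\W(\omega)\to\W(\omega')$ equals $\W(g)$ for a unique $g\in\Gamma(R)$ such that
$g\equiv1\bmod\m$ and $g\omega=\omega'$.
\end{theorem}

\begin{proof}
We first prove both parts for Artinian $R$.

1) The functor $\Def$ satisfies (H1) and (H2), and $T$ is finite-dimensional. By
Schlessinger's theorem \cite[Theorem 2.11]{S} it has a hull. This is a local base
$\mathcal H$ with a compatible system of deformation classes over its Artinian
quotients, with two properties. The tangent space of $\mathcal H$ maps bijectively
to $T$, and every such compatible system over a local base is induced from the one
over $\mathcal H$ by a local homomorphism.

Let $\mathcal S$ be the ring of formal power series on the vector space $\Omega$,
with maximal ideal $\mathfrak M$. Let $\mathcal J\subset\mathcal S$ be the ideal
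generated by the quadratic forms which express the Jacobi identity. Over
$\mathcal S/\mathcal J$ there is a tautological bracket $\omega^{\rm u}$. The
deformation $\W(\omega^{\rm u})$ is induced by a homomorphism
$\alpha:\mathcal H\to\mathcal S/\mathcal J$. By Corollary~\ref{cor_first}, $\alpha$
is bijective on tangent spaces. Therefore $\alpha$ is surjective, and lifts to
$\mathcal H$ of the coordinates on $\Omega$ generate its maximal ideal. So we may
write $\mathcal H=\mathcal S/\mathcal I$ with $\mathcal I\subset\mathcal J$, in
such a way that $\alpha$ is the natural projection.

Apply Lemma~\ref{lem_second} to the given deformation over
$\mathcal S/(\mathcal I+\mathfrak M^3)$. Modulo $\mathfrak M^2$ this deformation is
$\W(\omega^{\rm u})$. The lemma therefore gives
$\mathcal J\subset\mathcal I+\mathfrak M^3$. Since $\mathcal J$ is generated by
quadratic forms, $\mathcal J\cap\mathfrak M^3=\mathfrak M\mathcal J$. Thus
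\[
 \mathcal J=\mathcal I+(\mathcal J\cap\mathfrak M^3)
 =\mathcal I+\mathfrak M\mathcal J ,
\]
and $\mathcal I=\mathcal J$ by Nakayama's lemma. So every deformation over $R$ is
induced from $\W(\omega^{\rm u})$, as required.

2) We use induction on the length of $R$, the case $R=\C$ being trivial. Let
$\theta$ be the isomorphism, and choose $0\ne\iota\in\m$ with $\m\iota=0$. The map
$\Gamma(R)\to\Gamma(R/\iota)$ is surjective because $\Gamma$ is smooth. By
induction we may thus assume that $\omega'=\omega+\iota\nu$ with $\nu\in\Omega$,
and that $\theta$ is the identity modulo $\iota$.

Put $R'=R\times_{R/\iota}R$. The pair $(\mathrm{id},\theta)$ is an isomorphism
between the deformations $\W((\omega,\omega))$ and $\W((\omega,\omega'))$ over
$R'$. Consider the homomorphism
\[
 R'\longrightarrow\C[\ep],\qquad
 (r,r+z\iota)\longmapsto(r\bmod\m)+z\ep\quad(r\in R,\ z\in\C).
\]
It turns our isomorphism into one between $\W(0)$ and $\W(\ep\nu)$. Hence $\nu=0$
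by Corollary~\ref{cor_first}. Now $\theta=1+\iota D$ for an even derivation $D$ of
$F$ which preserves weights. By Lemma~\ref{lem_der}, $D$ comes from a unique
element of the Lie algebra of $\Gamma$. Then $g=1+\iota D\in\Gamma(R)$ fixes
$\omega$, since $\m\iota=0$, and $\W(g)=\theta$. The same induction gives the
uniqueness of $g$.

Finally let $R$ be any local base. Part 2) follows from the Artinian case by
uniqueness. For 1), let $V$ be a deformation and suppose that we have an
isomorphism $\theta_n:V/\m^nV\to\W(\omega_n)$. Choose an isomorphism
$\theta_{n+1}:V/\m^{n+1}V\to\W(\omega_{n+1})$. By 2), its reduction differs from
$\theta_n$ by an element of $\Gamma(R/\m^n)$. Lifting this element, we can change
$\theta_{n+1}$ and $\omega_{n+1}$ so that they reduce to $\theta_n$ and $\omega_n$.
We then pass to the limit in each weight.
\end{proof}

\begin{example}
Let $F$ have two even generators, of weights $2$ and $3$. Then
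$\g=\C^3\oplus\C^5$ and $\Omega$ has dimension $2$. In suitable coordinates, $x$
multiplies the bracket of $\C^3=\slt$, and $y$ multiplies the action of $\C^3$ on
$\C^5$. The Jacobi identity reads $y(y-x)=0$. The line $y=x$ gives the $\W_3$
algebra. On the line $y=0$ the action of $\slt$ is not inner, and one gets the
Virasoro algebra tensored with a free field of weight $3$.
\end{example}

\section{Conformal vectors and inner actions}\label{sec_conf}

In this section $R=\C[[s]]$ and $K=\C((s))$. Let $V$ be a deformation of $F$ over
$R$. By Theorem~\ref{th_main} we may take $V=\W(\omega)$ with $\omega\in\Lie(sR)$.

\begin{theorem}\label{th_inner}
Suppose that $V\otimes_RK$ has a conformal vector. Then $\slt$ acts on
$\g_\omega\otimes_RK$ through the adjoint action of a triple $e,h,f$. Hence
$V\otimes_RK$ is the Kac--Roan--Wakimoto algebra $\W(\g_\omega\otimes_RK,f)$.
\end{theorem}

\begin{proof}
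Multiplying the conformal vector by a power of $s$, we get an even element
$\ell\in V_2$ and an integer $N\ge1$ with $\ell_{(0)}=s^N\partial$. Adding to
$\ell$ an even element of $\partial V_1$ does not change $\ell_{(0)}$. Let $C$ be
the complex of Section~\ref{sec_ds} over $R/s^{N+1}$. We prove the following
statement for $n=0,\dots,N$.

\medskip
\noindent $(*_n)$ After such a change of $\ell$, there is an even
$u\in U_2\otimes R$ such that $[u,\g]\subset s^n\g_\omega$ and $\ell$ is
cohomologous to an element $E(u)+s^nr$ of $C$.
\medskip

For $n=0$ take $u=0$. Assume $(*_n)$. We first claim that
\begin{equation}\label{eq_adu}
 [u,\eta]\equiv s^N\ff\eta\pmod{s^{n+1}}\qquad(\eta\in\g).
\end{equation}
For $n=0$ both sides vanish. For $n\ge1$ apply Lemma~\ref{lem_wedge} to the ring
$R/s^{n+1}$, the ideal $I=(s^n)$ and the polynomial $p=1$. It gives
(\ref{eq_adu}), because $\ad\ell[1]=s^N\partial$ and $\partial$ acts on the wedge
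modes as $\ff$.

Let $n<N$. By (\ref{eq_adu}), $u$ is central modulo $s^{n+1}$. By
Lemma~\ref{lem_central}, both $QE(u)$ and $E(u)_{(0)}$ vanish modulo $s^{n+1}$.
Hence $r$ is a cocycle modulo $s$. Let $\bar r\in F_2$ be its class. By
Lemma~\ref{lem_qis}, the operator $\ell_{(0)}$ acts on $V/s^{n+1}V$ as
$s^n\bar r_{(0)}$. Since $n<N$, we obtain $\bar r_{(0)}=0$.

We have $F_2=U_2\oplus\partial U_1\oplus\Sym^2U_1$. The zero modes of the first
two summands vanish, while that of a non-zero element of $\Sym^2U_1$ acts
non-trivially on $U_1$. So $\bar r=u'+\partial a$ with even $u'\in U_2$ and
$a\in U_1$. Lift $a$ to $\tilde a\in V_1$. Replace $\ell$ by
$\ell-s^n\partial\tilde a$ and $u$ by $u+s^nu'$. As $\omega$ is divisible by $s$,
this gives $(*_{n+1})$.

For $n=N$, formula (\ref{eq_adu}) says that $s^{-N}\ad u\equiv\ff\pmod s$. Let
$\mathfrak D$ be the Lie algebra of even $R$-linear derivations of $\g_\omega$, and
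let $\mathfrak I$ be the ideal of those which become inner over $K$. We have shown
that the homomorphism $\slt\to\mathfrak D/\mathfrak I$ sends $\ff$ into
$s(\mathfrak D/\mathfrak I)$. Since $\slt$ is simple, its whole image lies in
$s(\mathfrak D/\mathfrak I)$. Since $\slt=[\slt,\slt]$, the image lies in
$s^{2^i}(\mathfrak D/\mathfrak I)$ for all $i$. It is therefore zero, as
$\mathfrak D/\mathfrak I$ is a finitely generated $R$-module.

So $\slt$ acts by inner derivations over $K$. Central extensions of $\slt$ split,
so the action lifts to a homomorphism from $\slt$ to the even part of
$\g_\omega\otimes_RK$. The last statement is Remark~\ref{rem_krw}.
\end{proof}

Suppose that $\omega\ne0$. Write $\omega=s^m\omega'$, where $\omega'$ has a non-zero
reduction $\nu\in\Lie(\C)$. By Lemma~\ref{lem_wedge}, $\nu$ is the leading term of
the commutator of wedge modes. Thus $\g_\nu$ is the finite Lie algebra of Bowcock
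and Watts. They showed that it is reductive, with an inner action of $\slt$, for
the bosonic positive-definite algebras which they call reductive \cite{BW}.

\begin{corollary}\label{cor_bw}
Suppose that $\g_\nu=\mathfrak z\oplus\mathfrak s_1\oplus\dots\oplus\mathfrak s_r$ is
a reductive Lie algebra with simple ideals $\mathfrak s_i$, and that $\slt$ acts
trivially on the center $\mathfrak z$. Let $\ff$ act on $\mathfrak s_i$ as
$\ad f_i$. Then
\[
 V\otimes_RK\cong\mathcal A\otimes\bigotimes_{i=1}^r\W^{k_i}(\mathfrak s_i,f_i),
 \qquad k_i\in s^{-2m}R^\times,
\]
where $\mathcal A$ is the affine vertex algebra of a Lie algebra of dimension
$\dim\mathfrak z$ with a non-degenerate invariant form.
\end{corollary}

\begin{proof}
Put $\mathfrak s=\bigoplus\mathfrak s_i$. By Whitehead's lemmas the inclusion
$\mathfrak s\subset\g_\nu$ lifts to $\g_{\omega'}$, and $\g_{\omega'}$ is isomorphic
to $\g_\nu\otimes R$ as an $\mathfrak s$-module. So
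$\g_{\omega'}=\mathfrak z'\oplus\bigoplus_i\mathfrak s_i\otimes R$, where
$\mathfrak z'$ is the centralizer of $\mathfrak s$. The summands are mutually
orthogonal ideals. The perfect ideals $\mathfrak s_i\otimes R$ are stable under
derivations, so all the summands are stable under $\slt$.

By Whitehead's first lemma, $\slt$ acts trivially on $\mathfrak z'$, and it acts on
$\mathfrak s_i\otimes R$ through a triple conjugate to its reduction modulo $s$. The
form on $\mathfrak s_i\otimes R$ is a unit multiple of the normalized one. Finally,
multiplication by $s^m$ identifies $\g_\omega$ with $\g_{\omega'}$ over $K$, the
latter carrying the form $s^{-2m}(\cdot|\cdot)$. Now use Remark~\ref{rem_krw}.
\end{proof}

\section{Algebraic families of $\W$-algebras}\label{sec_family}

\subsection{Completeness of the reduction}

A \emph{family} over an affine scheme $Z$ of finite type over $\C$ is a graded
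vertex algebra $V$ over $\C[Z]$ which is freely generated by finitely many
elements. We denote by $V_z$ its fibre at a complex point $z$. The family has a
\emph{free field limit} if $V_{z_0}\cong F(\g)$ for some point $z_0$ and some
$\g$. If $Z$ is an irreducible variety, the family is called \emph{conformal} if
$V\otimes\C(Z)$ has a conformal vector. This vector may have a pole at $z_0$.

\begin{remark}
A non-degenerate classical limit gives a free field limit. Suppose that the
brackets of the generators $x_i$ are divisible by a parameter $\hbar$. Suppose also
that the coefficients of $\one$ in $\hbar^{-1}[{x_i}_\lambda x_j]$ at $\hbar=0$ are
the brackets of a free field algebra. Put $\hbar=s^2$. In the brackets of the
generators $x_i/s$, a monomial with $n$ factors acquires the factor $s^n$. So the
fibre at $s=0$ is that free field algebra. In the setting of \cite{BW} one has
$\hbar=1/c$.
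\end{remark}

\begin{lemma}\label{lem_constr}
Let $V$ and $V'$ be families over $Z$ and $Z'$ whose fibres have the same graded
dimensions. There is a scheme $\mathcal Y$ of finite type over $Z\times Z'$ whose
points with values in a ring $A$ are the triples consisting of $z\in Z(A)$,
$z'\in Z'(A)$ and an isomorphism $V_z\to V'_{z'}$.
\end{lemma}

\begin{proof}
By Section~\ref{subsec_conv}, a homomorphism $V_z\to V'_{z'}$ is given by the
images of finitely many generators, subject to finitely many polynomial equations.
It is surjective if it is surjective in the weights of the generators of $V'$,
which is an open condition. A surjective homomorphism is bijective because the
ranks agree.
\end{proof}

\begin{theorem}\label{th_family}
Let $V$ be a family over $Z$ with a free field limit $V_{z_0}\cong F(\g)$.

1) There is a Zariski open neighbourhood of $z_0$ on which every fibre $V_z$ is
isomorphic to $\W(\omega)$ for some $\omega\in\Lie(\C)$.

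2) Suppose that $Z$ is an irreducible variety and $V$ is conformal. Then for all
$z$ in a dense Zariski open subset of $Z$, the fibre $V_z$ is a Kac--Roan--Wakimoto
algebra $\W(\mathfrak a,f)$. Here $\mathfrak a$ is a finite-dimensional complex Lie
superalgebra with an even non-degenerate invariant form and a triple $e,h,f$, and
$\mathfrak a\cong\g$ as a supermodule over $\slt$.
\end{theorem}

\begin{proof}
1) Let $Z'\subset\Omega$ be the subscheme defined by the Jacobi identity. It
carries the family $\W(\omega)$. Let $\mathcal Y$ be the scheme of
Lemma~\ref{lem_constr}, and let $\mathcal O$ be the completed local ring of $Z$ at
$z_0$. By Theorem~\ref{th_main}, the map $\operatorname{Spec}\mathcal O\to Z$
factors through $\mathcal Y$. Completion is faithfully flat, so the image of
$\mathcal Y$ in $Z$ contains all generizations of $z_0$. This image is
constructible by Chevalley's theorem. Hence it contains a neighbourhood of $z_0$,
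and each complex point of that neighbourhood lifts to a complex point of
$\mathcal Y$.

2) Choose an arc $\operatorname{Spec}\C[[s]]\to Z$ centered at $z_0$ for which
$\C[Z]\to\C[[s]]$ is injective. To construct one, pass to a resolution of
singularities and substitute algebraically independent power series for local
coordinates at a point over $z_0$. Let $Z'$ now be the scheme of pairs consisting
of a bracket $\omega$ and a triple in $\g_\omega$ whose adjoint action is the given
action of $\slt$. By Theorems~\ref{th_main} and~\ref{th_inner}, the scheme
$\mathcal Y$ has a $\C((s))$-point over the generic point of $Z$. So its image
contains a dense open subset of $Z$.
\end{proof}

\subsection{Algebras determined by their weights}

\begin{theorem}\label{th_unique}
Let $V$ be a conformal family with a free field limit over an irreducible variety.
Suppose that it has no generator of weight $1$ and exactly one of weight $2$. Then
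its general member is $\W^k(\mathfrak a,f)$ for a simple Lie superalgebra
$\mathfrak a$. In the following cases $f$ is principal and $\mathfrak a$ is as
indicated:
\[
\begin{array}{l|l|l}
\text{even generators}&\text{odd generators}&\mathfrak a\\ \hline
2,3,\dots,N&\text{none}&\mathfrak{sl}_N\\
2,4,\dots,2l&\text{none}&\mathfrak{so}_{2l+1}\text{ or }\mathfrak{sp}_{2l}\\
2,4,\dots,2l-2,\ l\quad(l\ge3)&\text{none}&\mathfrak{so}_{2l}\\
2,4,\dots,2l&l+\hf&\mathfrak{osp}_{1|2l}
\end{array}
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{th_family} the general member is $\W(\mathfrak a,f)$. Each generator
of weight $\Delta$ corresponds to one irreducible $\slt$-summand of $\mathfrak a$,
of dimension $2\Delta-1$. Let $\mathfrak t\subset\mathfrak a$ be the span of $e,h,f$.
By hypothesis $\mathfrak a$ has no trivial summand, and $\mathfrak t$ is its only
summand of dimension $3$.

An ideal which contains $\mathfrak t$ contains
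$[\mathfrak t,\mathfrak a]=\mathfrak a$. An ideal which does not contain
$\mathfrak t$ has no summand of dimension $3$, so it is orthogonal to $\mathfrak t$.
Its orthogonal complement is then an ideal containing $\mathfrak t$, and the
original ideal is zero. Thus $\mathfrak a$ is simple.

In the first three cases $\mathfrak a$ is a Lie algebra and $f$ is distinguished.
Suppose that $\mathfrak a$ is classical. In type $A$ a distinguished element is
principal. In the other types its Jordan blocks have distinct sizes, all odd in
the orthogonal case and all even in the symplectic case \cite{CM}. Each block of
size greater than $1$ contributes a summand of dimension $3$. So there is only one
such block, and $f$ is principal. The numbers $\Delta-1$ are then the exponents of
$\mathfrak a$. They determine $\mathfrak a$, apart from the pair $B_l$, $C_l$.

Suppose that $\mathfrak a$ is exceptional, so that its dimension is $14$, $52$,
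$78$, $133$ or $248$. In the three cases the dimension is $N^2-1$, $l(2l+1)$ and
$l(2l-1)$ respectively. The only possibility is $E_6$ in the second case, with
$l=6$. The centralizer of $f$ then has dimension $6$, so $f$ is principal. But the
exponents of $E_6$ are not $1,3,\dots,11$. Hence this case does not occur.

In the last case, the arguments above apply to the even part of $\mathfrak a$.
It is a simple Lie algebra of dimension $l(2l+1)$ in which $f$ is principal. It
acts non-trivially on the odd part, which has dimension $2l$, and it preserves a
symplectic form there. So it is $\mathfrak{sp}_{2l}$, acting by its standard
representation. The bracket of odd elements is determined by the invariance of the
form, and we obtain $\mathfrak a=\mathfrak{osp}_{1|2l}$.
\end{proof}

\begin{thebibliography}{FORT}

\bibitem[BDK]{BDK} B. Bakalov, A. De Sole and V. Kac, Computation of cohomology of
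vertex algebras, Japan. J. Math. 16 (2021), 81--154.

\bibitem[BFK]{BFK} R. Blumenhagen, M. Flohr, A. Kliem, W. Nahm, A. Recknagel and
R. Varnhagen, $\W$-algebras with two and three generators, Nucl. Phys. B361
(1991), 255--289.

\bibitem[BFH]{BFH} J. de Boer, L. Feh\'er and A. Honecker, A class of
$\W$-algebras with infinitely generated classical limit, Nucl. Phys. B420 (1994),
409--445.

\bibitem[BT]{BT} J. de Boer and T. Tjin, The relation between quantum $\W$ algebras
and Lie algebras, Comm. Math. Phys. 160 (1994), 317--332.

\bibitem[BS]{BS} P. Bouwknegt and K. Schoutens, $\W$ symmetry in conformal field
theory, Phys. Rep. 223 (1993), 183--276.

\bibitem[BW]{BW} P. Bowcock and G. Watts, On the classification of quantum
$\W$-algebras, Nucl. Phys. B379 (1992), 63--95.

\bibitem[CM]{CM} D. Collingwood and W. McGovern, Nilpotent orbits in semisimple
Lie algebras, Van Nostrand Reinhold, 1993.

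\bibitem[CKL]{CKL} T. Creutzig, V. Kovalchuk, A. Linshaw, A. Song and U. R. Suh,
Universal $2$-parameter $\mathcal N=2$ supersymmetric $\W_\infty$-algebra,
arXiv:2604.20750.

\bibitem[CL]{CL} T. Creutzig and A. Linshaw, Trialities of $\W$-algebras, Camb. J.
Math. 10 (2022), 69--194.

\bibitem[DK1]{DK1} A. De Sole and V. Kac, Freely generated vertex algebras and
non-linear Lie conformal algebras, Comm. Math. Phys. 254 (2005), 659--694.

\bibitem[DK2]{DK2} A. De Sole and V. Kac, The variational Poisson cohomology,
Japan. J. Math. 8 (2013), 1--145.

\bibitem[FORT]{FORT} L. Feh\'er, L. O'Raifeartaigh, P. Ruelle and I. Tsutsui, On
the completeness of the set of classical $\W$-algebras obtained from DS
reductions, Comm. Math. Phys. 162 (1994), 399--431.

\bibitem[FOT]{FOT} L. Feh\'er, L. O'Raifeartaigh and I. Tsutsui, The vacuum
preserving Lie algebra of a classical $\W$-algebra, Phys. Lett. B316 (1993),
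275--281.

\bibitem[FF]{FF} B. Feigin and E. Frenkel, Quantization of the Drinfeld--Sokolov
reduction, Phys. Lett. B246 (1990), 75--81.

\bibitem[GS]{GS} P. Goddard and A. Schwimmer, Factoring out free fermions and
superconformal algebras, Phys. Lett. B214 (1988), 209--214.

\bibitem[KRW]{KRW} V. Kac, S.-S. Roan and M. Wakimoto, Quantum reduction for affine
superalgebras, Comm. Math. Phys. 241 (2003), 307--342.

\bibitem[KW]{KW} V. Kac and M. Wakimoto, Quantum reduction and representation
theory of superconformal algebras, Adv. Math. 185 (2004), 400--458.

\bibitem[KWY]{KWY} V. Kac, W. Wang and C. Yan, Quasifinite representations of
classical Lie subalgebras of $\W_{1+\infty}$, Adv. Math. 139 (1998), 56--140.

\bibitem[KL]{KL} S. Kanade and A. Linshaw, Universal two-parameter even spin
$\W_\infty$-algebra, Adv. Math. 355 (2019), arXiv:1805.11031.

\bibitem[KaW]{KaW} H. Kausch and G. Watts, A study of $\W$-algebras using Jacobi
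identities, Nucl. Phys. B354 (1991), 740--768.

\bibitem[KQ]{KQ} V. Kovalchuk and F. Qi, First-order deformations of freely
generated vertex algebras, preprint, 2024.

\bibitem[L]{L} A. Linshaw, Universal two-parameter $\W_\infty$-algebra and vertex
algebras of type $\W(2,3,\dots,N)$, Compos. Math. 157 (2021), 12--82.

\bibitem[S]{S} M. Schlessinger, Functors of Artin rings, Trans. Amer. Math. Soc.
130 (1968), 208--222.

\end{thebibliography}

\end{document}
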